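\documentclass[oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\MI}{\mathrm{I}}
\newcommand{\ep}{\epsilon}

\begin{document}

\title[On the density of states of the Anderson model]{On the density of states of the one-dimensional Anderson model with singular potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be the density of states of the Anderson model on $\Z$, with a compactly supported single-site distribution $p$ that is not a point mass. Let $h\in(0,\infty]$ be the Shannon entropy of $p$ and $\gamma(E)$ the Lyapunov exponent. We show that $N$ is absolutely continuous on $\{\gamma<h\}$, and that its local dimension is $\min\{1,h/\gamma(E)\}$ at $N$-almost every $E$. In particular, the density of states of the Anderson--Bernoulli model is absolutely continuous for every small coupling, and $N$ is absolutely continuous at every coupling when $p$ is not purely atomic. The proof rests on an entropy increase result for Furstenberg measures which needs no Diophantine assumption.
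\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $p$ be a compactly supported probability measure on $\R$ that is not a point mass, and let $(V_n)_{n\in\Z}$ be independent random variables with law $p$. The Anderson model is the random operator on $\ell^2(\Z)$ given by
\[
(\cH\psi)(n)=\psi(n+1)+\psi(n-1)+V_n\psi(n).
\]
Its density of states is the probability measure $N(B):=\Ex\langle\delta_0,1_B(\cH)\delta_0\rangle$. This is the limiting distribution of the eigenvalues in large boxes. It has no atoms, and its support is $\operatorname{supp}p+[-2,2]$ (see \cite{CL}).

Two quantities will govern the regularity of $N$. The first is the Lyapunov exponent
\[
\gamma(E):=\lim_{n\to\infty}\frac1n\Ex\log\|A_{V_1}(E)\cdots A_{V_n}(E)\|,\qquad
A_a(E):=\begin{pmatrix}E-a&-1\\1&0\end{pmatrix},
\]
which is positive and continuous on $\R$. The second is the entropy $h:=-\sum_a p\{a\}\log p\{a\}$, where we set $h:=\infty$ if $p$ is not purely atomic. All logarithms are to base $2$.

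When $p$ is regular, so is $N$. Wegner \cite{We} showed that a bounded density for $p$ gives a bounded density for $N$. Simon and Taylor \cite{ST} and Campanino and Klein \cite{CK} obtained differentiability of $N$ under regularity or Fourier decay assumptions on $p$. For general $p$, Le Page \cite{LP} proved that $N$ is H\"older continuous.

The basic singular example is the Anderson--Bernoulli model, in which $V_n=\pm\lambda$ with equal probabilities. By an argument of Halperin, made rigorous in \cite{ST}, the H\"older exponent of $N$ tends to $0$ as $\lambda\to\infty$. Carmona, Klein and Martinelli \cite{CKM} showed that $N$ has a singular part for large $\lambda$, and Martinelli and Micheli \cite{MM} that it is then purely singular. Obstructions to H\"older regularity in terms of the ratio of entropy to Lyapunov exponent were found for more general cocycles by Bezerra and Duarte \cite{BD}.

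At weak disorder, Bourgain \cite{Bo1} and Hart and Vir\'ag \cite{HV} proved that, away from the centre and edges of the band, the H\"older exponent tends to $1$ as $\lambda\to0$. Bourgain \cite{Bo2} also showed that $N$ has a density in the bulk for certain small algebraic $\lambda$. To our knowledge it has remained open whether $N$ is absolutely continuous for all small $\lambda$, and where the transition to singularity takes place.

These questions are tied to the Furstenberg measure $\nu_E$, the unique stationary measure of the random matrix $A_{V_1}(E)$ on the projective line. For such measures one has the following result.

\begin{thm}[Hochman--Solomyak, \cite{HS}]\label{thm:HS}
Let $\mu$ be a finitely supported probability measure on $\mathrm{SL}(2,\R)$ whose support is Diophantine and generates a Zariski dense subgroup. Then its Furstenberg measure has dimension $\min\{1,h_{RW}/(2\gamma)\}$, where $h_{RW}$ is the random walk entropy and $\gamma$ the Lyapunov exponent of $\mu$.
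\end{thm}

Here Diophantine means that distinct products of length $n$ are at least exponentially far apart. This holds for matrices with algebraic entries, but the algebraic energies form an $N$-null set, and we know of no way to verify the condition at $N$-typical energies.

Theorem \ref{thm:HS} is proved by the method of entropy increase under convolution. The method was introduced by Hochman \cite{Ho}, and was extended to self-affine measures by B\'ar\'any, Hochman and Rapaport \cite{BHR} and, in higher dimensions, by Rapaport \cite{Ra}. For self-similar measures on the line, separation assumptions were recently removed in \cite{OAI,KK}. In this paper we apply the method to the density of states.

\subsection{Statement of results}

\subsubsection{The density of states}

An eigenvalue localized near the origin is determined to accuracy about $2^{-2\gamma n}$ by $2n$ values of the potential, and these carry $2hn$ bits. Our main theorem shows that this count is the only obstruction to regularity.

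\begin{thm}\label{thm:main}
Let $p$ be compactly supported and not a point mass. Then:
\begin{enumerate}
\item the restriction of $N$ to $\{E:\gamma(E)<h\}$ is absolutely continuous;
\item for $N$-almost every $E$,
\[
\lim_{r\downarrow0}\frac{\log N([E-r,E+r])}{\log r}=\min\Big\{1,\frac{h}{\gamma(E)}\Big\}.
\]
\end{enumerate}
In particular, the restriction of $N$ to $\{E:\gamma(E)>h\}$ is singular.
\end{thm}

\begin{cor}\label{cor:weak}
For every such $p$ and all sufficiently small $\lambda>0$, the density of states for the potential $(\lambda V_n)$ is absolutely continuous on $\R$. For the Anderson--Bernoulli model this holds whenever $0<\lambda\le0.43$.
\end{cor}

The next corollary is the case $h=\infty$. It applies, for instance, when $p$ is a Cantor measure of arbitrarily small dimension.

\begin{cor}
If $p$ is not purely atomic, then $N$ is absolutely continuous.
\end{cor}

\begin{rem}
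On the critical set $\{\gamma=h\}$ the theorem gives dimension one, but it does not decide absolute continuity there.
\end{rem}

\subsubsection{The Furstenberg measures}

Write $\alpha(E)$ for the dimension of $\nu_E$. Theorem \ref{thm:main} depends on the following statement, which allows arbitrary $p$.

\begin{thm}\label{thm:furst}
For all but countably many $E\in\R$ we have $\alpha(E)=\min\{1,h/(2\gamma(E))\}$.
\end{thm}

\subsection{An outline of the proofs}

\subsubsection{An entropy increase result}

We follow the scheme of \cite{Ho,BHR,Ra}. If the dimension is not full, then acting on the measure by a random group element of positive entropy must create new entropy. Stationarity leaves no room for this, so the entropy of the random walk must already be visible at the natural scale of the cylinder measures.

Fix $E$, let $\mu$ be the law of $A_{V_1}(E)$, and equip $G:=\mathrm{SL}(2,\R)$ with a left-invariant Riemannian metric $d_G$. We write $\MI$ for mutual information.

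\begin{thm}\label{thm:inc}
Suppose that $\alpha(E)<1$. There exist $\beta,M,C>0$ such that the following holds for all large $m$. Let $\theta$ be a probability measure on a set $F\subset G$ with $|F|\le2^{\beta m}$ and $\operatorname{diam}F\le2^{-Mm}$. If $g\sim\theta$, $u\sim\mu^{*m}$ and $\xi\sim\nu_E$ are independent, then
\[
H(\theta)\le C\,\MI(g;gu\xi\mid u)+C.
\]
\end{thm}

No lower bound is imposed on the distances in $F$, and this is why no Diophantine condition is needed. As in \cite{OAI,KK}, entropy has to be collected from arbitrarily small scales. In place of an inverse theorem we use the fact that, seen from the random cylinder $u\nu_E$, two nearby elements of $F$ differ by a translation whose size is smoothly distributed. A measure of dimension less than one hardly overlaps such translates of itself. The smoothness comes from a theorem of Li \cite{Li}.

\subsubsection{Decompositions of the density of states}

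Identify the projective line with $\R/\pi\Z$. Formally, the density of $N$ at $E$ is half the density of $\nu_E*\nu_E$ at $\pi/2$. (Related formulas for the rotation number appear in \cite{GK}.) We condition on the potential in a long box and freeze the energy. This splits $N$ into pieces, each a linear projection of a product of two M\"obius images of $\nu_E$. The coefficients of the projection are again smoothly distributed, so the Fourier proof of Marstrand's theorem (see \cite{Fa}) applies. The pieces have dimension $2\alpha(E)$ when this is less than one, and are smooth when it exceeds one.

Averaging over the scaling ratios of cylinders is an idea used in \cite{HSh}. Absolute continuity of convolutions of nonlinear fractal measures is studied in \cite{ARW}. The additional difficulty here is that the measures vary with the energy and are not uniformly hyperbolic.

\subsubsection*{Structure of the paper}

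Section \ref{sec:pre} collects notation and known results, and Section \ref{sec:est} contains two entropy estimates for $\nu_E$. Theorem \ref{thm:inc} is proved in Section \ref{sec:inc} and Theorem \ref{thm:furst} in Section \ref{sec:asym}. The decomposition of $N$ occupies Section \ref{sec:dec}, and the main results are deduced in Section \ref{sec:main}. The principal notation is as follows.

\begin{center}
\begin{tabular}{|c|l|}
\hline
$\T$, $\hat x$, $\D_t$ & projective line, unit vector, dyadic partition (\S\ref{ss:setup})\\\hline
$A_w(E)$ & transfer matrix of a word $w$ (\S\ref{ss:setup})\\\hline
$\mu_E$, $\nu_E$, $\alpha(E)$ & step law, Furstenberg measure, its dimension (\S\ref{ss:rmp})\\\hline
$\xi_\pm$, $\Theta$ & directions of the decaying solutions, their mismatch (\S\ref{ss:weyl})\\\hline
$\Gamma_k$, $\rho_k$ & Poisson kernel on $\T$, smoothed density of states (\S\ref{ss:weyl})\\\hline
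\end{tabular}
\end{center}

\section{Preliminaries}\label{sec:pre}

\subsection{The setup}\label{ss:setup}

Fix $p$, and a compact interval $I$ containing the $1$-neighbourhood of $\operatorname{supp}N$. The letters $c,C$ denote positive constants which may change from line to line. They, and the constants implied by $O(\cdot)$ and $\asymp$, may depend on $p$. When a single energy is fixed we drop it from the notation and let the constants depend on it.

For a word $w=(a_1,\dots,a_n)$ put $A_w(E):=A_{a_1}(E)\cdots A_{a_n}(E)$. We identify the projective line with $\T:=\R/\pi\Z$ through $\hat x:=(\cos x,\sin x)$, and denote its metric by $d$. Let $\D_t$ be the partition of $\T$ into $2^t$ equal arcs, or the level-$t$ dyadic partition of $\R$, and let $\D_t(x)$ be the atom containing $x$. For $g\in G$,
\begin{equation}\label{eq:dist}
|\sin(gx-gy)|=\frac{|\sin(x-y)|}{|g\hat x|\,|g\hat y|}.
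\end{equation}
Let $x_g\in\T$ be the major axis of the image of the unit disc under $g$, and let $y_g\in\T$ be the most contracted direction. Then
\begin{equation}\label{eq:svd}
|g\hat x|\ge\|g\|\,|\sin(x-y_g)|,\qquad|\sin(gx-x_g)|\le\frac1{\|g\|\,|g\hat x|}.
\end{equation}

\subsection{Entropy}

We use the standard properties of entropy and mutual information, in particular the chain rule. Recall that $\MI(X;Y)$ is the expected relative entropy of the law of $Y$ given $X$ with respect to the law of $Y$. Put $\Psi(x):=\log(1/x)+(x-1)\log e$. This function is nonnegative and convex, it decreases on $(0,1]$, and $\Psi(x)\ge c\log(1/x)$ for $x\le3/4$. By Jensen's inequality, the relative entropy of two probability measures satisfies
\begin{equation}\label{eq:KL}
\mathrm{KL}(P\|P')\ge P(\Omega)\,\Psi\big(P'(\Omega)/P(\Omega)\big)\quad\text{whenever }P(\Omega)>0.
\end{equation}

\subsection{Products of random matrices}\label{ss:rmp}

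Let $\mu_E$ be the law of $A_{V_1}(E)$. For $a\ne a'$ the matrices $A_aA_{a'}^{-1}$ and $A_a^{-1}A_{a'}$ are nontrivial upper and lower triangular unipotents. Hence the support of $\mu_E$ generates a Zariski dense subgroup for every $E\in\R$. For each $x$, the points $A_{V_1}(E)\cdots A_{V_n}(E)x$ converge almost surely to a limit which is independent of $x$ and has law $\nu_E$. Below $u\sim\mu_E^{*m}$, and $\xi\sim\nu_E$ is independent of $u$.

\smallskip\noindent\textbf{(R1)} For every $\ep>0$ there are $c,C>0$ such that for all $E\in I$, $x\in\T$ and $m\le n$,
\[
\Pb\big(\big|\log|u\hat x|-\gamma(E)m\big|>\ep n\big)\le C2^{-cn},
\]
and likewise for $\log\|u\|$. Indeed, $\frac1m\Ex\log|u\hat x|\to\gamma(E)$ uniformly in $x$ \cite[Chapter 4]{BQ}, and $\gamma$ is continuous \cite{FK}. So one block length gives accuracy $\ep/2$ for all $x$ and all energies near a given one, and the claim follows from Azuma's inequality and compactness. By \eqref{eq:dist} we get, uniformly in $E\in I$ and $x,y\in\T$,
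\begin{equation}\label{eq:contr}
\Ex\,d(ux,uy)\le C2^{-cm}.
\end{equation}

\noindent\textbf{(R2)} (Guivarc'h; see \cite[Theorem 14.1]{BQ}.) For each $E$ there are $c,C>0$ with $\nu_E(B(y,r))\le Cr^c$ for all $y$ and $r$. By \eqref{eq:contr}, also $\Pb(ux\in B(y,r))\le Cr^c+C2^{-cm}$ for all $x$.

\smallskip\noindent\textbf{(R3)} (Ledrappier, Hochman--Solomyak \cite{HS}; see also \cite{LL}.) The measure $\nu_E$ is exact dimensional, and its Furstenberg entropy is $2\gamma(E)\alpha(E)$. Thus
\[
H(\nu_E,\D_t)=\alpha(E)t+o(t)\quad\text{and}\quad\MI(u;u\xi)=2\gamma(E)\alpha(E)m.
\]

\noindent\textbf{(R4)} (The spectral gap theorem of Li \cite{Li}.) For each $E$ there are $\tau_0,C>1$ and $\varrho\in(0,1)$ such that for all $m$, all $x\in\T$, all real $\tau$ with $|\tau|\ge\tau_0$ and all Lipschitz $f:\T\to\mathbb C$,
\[
\big|\Ex\big(|u\hat x|^{i\tau}f(ux)\big)\big|\le C|\tau|\varrho^m\|f\|_{\mathrm{Lip}}.
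\]

We use (R4) only through the next lemma.

\begin{lem}\label{lem:smooth}
For each $E$ there are $c,C>0$ such that for every nonzero quadratic form $Q$ on $\R^2$, every $v\ne0$, every interval $J$ and every $m$,
\[
\Pb(\log|Q(uv)|\in J)\le C|J|+C2^{-cm}.
\]
\end{lem}

\begin{proof}
Normalize so that $v=\hat x$ and $\max_y|Q(\hat y)|=1$. Put $\eta:=\varrho^{m/4}$. We may assume $\eta\le|J|\le1$. The set $\{y:|Q(\hat y)|<\eta\}$ lies in two arcs of length $O(\sqrt\eta)$, so by (R2) it contains $ux$ with probability at most $C2^{-cm}$. The function
\[
f_\tau(y):=\min\{1,|Q(\hat y)|/\eta\}\,|Q(\hat y)|^{i\tau}
\]
has Lipschitz norm $O((1+|\tau|)/\eta)$. Majorize the indicator of $J$ by a Fej\'er kernel. The remaining probability is then at most
\[
C|J|\int_{|\tau|\le1/\eta}\big|\Ex\big(|u\hat x|^{2i\tau}f_\tau(ux)\big)\big|\,d\tau\le C|J|(\tau_0+\eta^{-4}\varrho^m)\le C|J|.\qedhere
\]
\end{proof}

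\subsection{Weyl functions}\label{ss:weyl}

Put $V^+:=(V_1,V_2,\dots)$ and $V^-:=(V_0,V_{-1},\dots)$. Let $\xi_\pm(E)\in\T$ be the limit points associated with these sequences. They are independent with law $\nu_E$. Set
\[
\Theta(E):=\xi_+(E)+\xi_-(E)-\pi/2.
\]
For $\operatorname{Im}z>0$ let $t_\pm(z)$ be the continued fraction $z-V^\pm_1-1/(z-V^\pm_2-\cdots)$, where $V_i^\pm$ is the $i$th term of $V^\pm$. Let $t^{(n)}_\pm$ be its truncation to $n$ terms. Define
\[
\zeta:=-\frac{t_+-i}{t_++i}\cdot\frac{t_--i}{t_-+i},\qquad\cP(\zeta):=\operatorname{Re}\frac{1+\zeta}{1-\zeta},
\]
and define $\zeta^{(n)}$ in the same way from $t_\pm^{(n)}$. By the Schur complement formula, the block of $(\cH-z)^{-1}$ on the sites $0,1$ is the inverse of $\left(\begin{smallmatrix}-t_-&1\\1&-t_+\end{smallmatrix}\right)$. Its trace is $i(1+\zeta)/(1-\zeta)$. Writing $P_y$ for the Poisson kernel on $\R$, we get
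\begin{equation}\label{eq:PN}
\Ex\,\cP(\zeta(E+iy))=2\pi(P_y*N)(E).
\end{equation}

For $k\ge1$ and $\vartheta\in\T$ put $r_k:=1-2^{-k}$ and
\[
\Gamma_k(\vartheta):=\cP(r_ke^{-2i\vartheta})=\sum_{l\in\Z}r_k^{|l|}e^{2il\vartheta},\qquad\rho_k(E):=\Ex\,\Gamma_k(\Theta(E)).
\]
Note that $\Gamma_k(\vartheta)\asymp2^{-k}/(2^{-2k}+d(\vartheta,0)^2)$. For real $E$, the number $t_\pm^{(n)}(E)$ is the cotangent of $A_{V_1^\pm}(E)\cdots A_{V_n^\pm}(E)0$, so $\zeta^{(n)}(E)\to e^{-2i\Theta(E)}$ almost surely. Apply the Poisson formula to the bounded harmonic function $\cP(r_k\zeta^{(n)})$ and let $n\to\infty$, using Fubini's theorem and dominated convergence. This shows that almost surely, for all $E$ and $y>0$,
\begin{equation}\label{eq:Prho}
\cP(r_k\zeta(E+iy))=\big(P_y*(\Gamma_k\circ\Theta)\big)(E).
\end{equation}

\begin{lem}\label{lem:weyl}
Let $z=E+iy$ with $E\in I$ and $0<y\le1$, and let $n\ge2$. Then $|\zeta(z)|$ and $|\zeta^{(n)}(z)|$ are at most $1-cy$, and
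\[
\Ex|\zeta(z)-\zeta^{(n)}(z)|\le Cy^{-1}2^{-cn}.
\]
\end{lem}

\begin{proof}
Each continued fraction has the form $t=z-a-1/t'$ with $\operatorname{Im}t'\ge y$. Hence $\operatorname{Im}t\ge y(1+|t'|^{-2})\ge cy|t+i|^2$, which gives the first claim.

Let $\pi_j$ be the polynomials defined by $\pi_0=0$, $\pi_1=1$ and $\pi_{j+1}=(z-V^\pm_j)\pi_j-\pi_{j-1}$. Both $-1/t_\pm$ and $-1/t^{(n)}_\pm$ lie in the Weyl disc, whose diameter is $(y\sum_{j\le n}|\pi_j(z)|^2)^{-1}$ (see \cite{CL}). The $\pi_j$ have real zeros, so $|\pi_j(z)|\ge|\pi_j(E)|$. By (R1), $\pi_n(E)^2+\pi_{n-1}(E)^2\ge2^{cn}$ outside an event of probability $C2^{-cn}$. Since $\zeta$ is a bounded Lipschitz function of $(-1/t_+,-1/t_-)$, the second claim follows.
\end{proof}

If $2^{-k}\le y$, the first claim and Harnack's inequality give $\cP(r_k\zeta(z))\asymp\cP(\zeta(z))$. So by \eqref{eq:PN} and \eqref{eq:Prho},
\begin{equation}\label{eq:comp}
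P_y*\rho_k\asymp P_y*N\ \text{ on }I,\qquad\text{for }2^{-k}\le y\le1.
\end{equation}
Taking $y=1$ gives $\int\rho_k(E)(1+E^2)^{-1}dE\le C$.

\section{Entropy estimates}\label{sec:est}

In Sections \ref{sec:est}--\ref{sec:asym} the energy is fixed. We first bound the entropy of the components of $\nu$ from above, uniformly in the scale.

\begin{lem}\label{lem:window}
As $j\to\infty$ we have $\sup_{t\ge0}H(\nu,\D_{t+j}\mid\D_t)\le\alpha j+o(j)$.
\end{lem}

\begin{proof}
Put $m:=\lceil j/(2\gamma)\rceil$. If $t\le Cm$, the bound follows from (R3). If $t>Cm$ with $C$ large, the derivative of $u$ on $\D_t(\xi)$ is comparable to $|u\hat\xi|^{-2}$. Hence, by (R1),
\[
H\big(\D_{t+j}(u\xi)\mid u,\D_t(\xi)\big)\le\Ex\log^+\big(2^j|u\hat\xi|^{-2}\big)+O(1)=o(j).
\]
Since $u\xi$ has law $\nu$,
\[
H(\nu,\D_{t+j})\le\MI(u;u\xi)+H(\D_{t+j}(u\xi)\mid u)\le2\gamma\alpha m+H(\nu,\D_t)+o(j).\qedhere
\]
\end{proof}

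The second estimate says that heavy cells are exponentially rare. For self-similar measures a result of this kind appears in \cite{SS}.

\begin{lem}\label{lem:LD}
For $0<s<\alpha$ there are $c,C>0$ such that $\nu\{x:\nu(\D_t(x))>2^{-st}\}\le C2^{-ct}$ for all $t\ge0$.
\end{lem}

\begin{proof}
Fix $s<s'<s''<\alpha$. Let $\ep>0$ be small, let $j$ be large with respect to $\ep$, and put $\delta:=1/j$ and $S(t):=\sum_{D\in\D_t}\nu(D)^{1+\delta}$. We show that $S(t+j)\le2^{-s'}S(t)$ for all $t$. Then $S(t)\le C2^{-\delta s't}$, and the lemma follows from Markov's inequality.

Let $g$ be the first of the products $A_{V_1}\cdots A_{V_n}$ with $\|g\|^2\ge2^t$, so that $\|g\|^2\asymp2^t$. Let $\xi'\sim\nu$ be independent of $g$. Then $\xi:=g\xi'$ has law $\nu$. By \eqref{eq:svd} and (R2),
\begin{equation}\label{eq:tail}
\Pb\big(d(\xi,x_g)>2^{i-t}\mid g\big)\le C2^{-ci}\qquad(i\ge0).
\end{equation}
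Put $Y:=g\nu(\D_{t+j}(\xi))/g\nu(\D_t(\xi))$. For $D'\subset D\in\D_t$, the ratio $\nu(D')/\nu(D)$ is the expectation of $g\nu(D')/g\nu(D)$ given $\xi\in D$. Jensen's inequality therefore gives
\begin{equation}\label{eq:jensen}
S(t+j)\le\Ex\big(\nu(\D_t(\xi))^\delta\,Y^\delta\big).
\end{equation}

By \eqref{eq:dist}, the numerator of $Y$ is at most $\nu(B(\xi',C2^{-j}))$. By \eqref{eq:tail}, the denominator exceeds a positive constant depending only on $\ep$ with conditional probability at least $1-\ep/2$. Since $\nu$ is exact dimensional and $j$ is large, the event $\Omega:=\{Y>2^{-s''j}\}$ satisfies $\Pb(\Omega\mid g)\le\ep$.

H\"older's inequality gives $\Ex\,\nu(B(\xi,2^{i-t}))^\delta\le C2^{\delta i}S(t)$ for $i\ge0$. By \eqref{eq:tail}, the same bound holds for $\Ex\,\nu(B(x_g,2^{i-t}))^\delta$. Splitting according to the size of $d(\xi,x_g)$, we obtain for small $\delta$
\[
\Ex\big(1_\Omega\,\nu(\D_t(\xi))^\delta\big)\le C\sum_{i\ge0}\min\{\ep,2^{-ci}\}\,2^{\delta i}S(t)\le C\sqrt\ep\,S(t).
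\]
As $Y\le1$, \eqref{eq:jensen} yields $S(t+j)\le(2^{-s''}+C\sqrt\ep)S(t)\le2^{-s'}S(t)$.
\end{proof}

\section{Entropy growth under convolution}\label{sec:inc}

In this section we assume $\alpha<1$ and prove Theorem \ref{thm:inc}.

\subsection{Distinguishing two nearby elements}

\begin{lem}\label{lem:pair}
There exist $\ep,\kappa,c_1\in(0,1)$ and $M>1$ such that for all large $m$ and every $0<r\le2^{-(M-1)m}$ there is a Borel set $X_r\subset\T$ with $\nu(X_r)\ge\kappa$ and
\[
\Pb(gu\xi\in g'uX_r)\le2^{-c_1m}\quad\text{whenever }r2^{-\ep m}\le d_G(g,g')\le r2^{\ep m}.
\]
\end{lem}

\begin{proof}
Fix $\alpha<\alpha'<1$. Take $\ep$ such that $8\ep$ is smaller than the exponent $c$ in Lemma \ref{lem:smooth}, and let $M$ be large. Put $j:=\lceil\ep m\rceil$, and choose an integer $t\ge0$ with $2^{-t}\asymp r2^{(2\gamma-4\ep)m}$. Let $X_r$ be the union of the arcs $D'\in\D_{t+j}$ with $\nu(D')\ge2^{-\alpha'j}\nu(D)>0$, where $D'\subset D\in\D_t$. Each atom of $\D_t$ contains at most $2^{\alpha'j}$ of these arcs. By Lemma \ref{lem:window} and Markov's inequality, $\nu(X_r)\ge\kappa:=\frac12(1-\alpha/\alpha')$.

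Fix $x\in\T$ and put $f:=g'^{-1}g$. It suffices to bound $\Pb(u^{-1}fux\in X_r)$. The quadratic form $Q(v):=\det(v,fv)$ has norm comparable to $d_G(g,g')$, and
\[
\det(\hat x,u^{-1}fu\hat x)=Q(u\hat x)=:s.
\]
Since $M$ is large, $u^{-1}fu$ is within $2^{-9\ep m}$ of the identity. Hence
\[
u^{-1}fux=x+s\big(1+O(2^{-9\ep m})\big).
\]
By (R1) and (R2), outside an event of probability $C2^{-cm}$ we have $2^{-t}\le|s|\le2^{-t+7\ep m}<1$. In that case $u^{-1}fux=x+s+O(2^{-t-j})$.

Consider one of the $O(m)$ dyadic ranges $T\le|s|\le2T$ which cover these values. If $u^{-1}fux\in X_r$, then $s$ lies in a deterministic union of $O(T2^{t+\alpha'j})$ intervals of length $O(2^{-t-j})$. We have $2^{-t-j}/T\ge2^{-8\ep m-1}$, so Lemma \ref{lem:smooth} bounds the probability of each interval by $O(2^{-t-j}/T)$. The total probability is thus at most $Cm2^{-(1-\alpha')j}+C2^{-cm}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:inc}}

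We may assume $F=\operatorname{supp}\theta$. Put $\beta:=\min\{\ep,c_1/5\}$ and $\ep_i:=2^{-i\beta m}$. Call the classes of the equivalence relation on $F$ generated by $d_G(g,g')\le\ep_i$ the clusters of level $i$. They form nested partitions, starting with $\{F\}$ and ending with singletons.

Consider all pairs $(S,S')$, where $S$ is a cluster of some level $i$ and $S'\subsetneq S$ is a cluster of level $i+1$. There are fewer than $2|F|$ of them. Put $q:=\theta(S')/\theta(S)$, and let $P_S$ be the law of $(u,gu\xi)$ given $g\in S$. By the chain rule,
\begin{equation}\label{eq:tree}
H(\theta)=\sum_{(S,S')}\theta(S')\log\frac1q,\qquad\MI(g;gu\xi\mid u)=\sum_{(S,S')}\theta(S')\,\mathrm{KL}(P_{S'}\|P_S).
\end{equation}

Suppose that $2^{-3\beta m}\le q\le1/2$. Distances between $S'$ and $S\setminus S'$ lie in $(\ep_{i+1},|F|\ep_i]$, and $\ep_i\le2^{\beta m}\operatorname{diam}F$. So Lemma \ref{lem:pair} applies to them with $r=\ep_i$. Let $\Omega$ be the set of $(u,y)$ with $y\in g'uX_r$ for some $g'\in S'$. Then $P_{S'}(\Omega)\ge\kappa$, and for large $m$
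\[
P_S(\Omega)\le qP_{S'}(\Omega)+|F|2^{-c_1m}\le\tfrac32qP_{S'}(\Omega).
\]
By \eqref{eq:KL}, $\mathrm{KL}(P_{S'}\|P_S)\ge\kappa\Psi(3q/2)\ge c\log(1/q)$.

The pairs with $q<2^{-3\beta m}$ contribute at most $2|F|\cdot3\beta m2^{-3\beta m}\le1$ to $H(\theta)$. A pair with $q>1/2$ contributes at most $\theta(S\setminus S')\log e$. This is at most $\log e$ times the contribution of the other pairs with the same $S$, all of which have $q<1/2$. The theorem now follows from \eqref{eq:tree}. \qed

\section{Asymptotic entropies of convolutions}\label{sec:asym}

Here we deduce Theorem \ref{thm:furst}. We keep $\beta$ and $M$ from Theorem \ref{thm:inc}, with $M$ so large that $\|A_a\|^2\le2^M$ on $\operatorname{supp}p$.

\subsection{Preparations}

We first extend Theorem \ref{thm:inc} to elements which are not finitely valued.

\begin{lem}\label{lem:reps}
Suppose that $\alpha<1$ and $m$ is large. Let $g$ be a random element of $G$ and let $Z,\Lambda$ be finitely valued random variables, with $(g,Z,\Lambda)$ independent of $(u,\xi)$. Assume that:
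\begin{enumerate}
\item given $Z$, the element $g$ lies in a set of diameter at most $2^{-Mm}$, and $\Lambda$ takes at most $2^{\beta m}$ values;
\item for an independent copy $(g',\Lambda')$ of $(g,\Lambda)$, we have $\Pb(g=g',\Lambda\ne\Lambda')=0$.
\end{enumerate}
Then $H(\Lambda\mid Z)\le C\,\MI(g;gu\xi\mid Z,u)+C$.
\end{lem}

\begin{proof}
Condition on $Z$. Let $\mathbf g=(g_\lambda)_\lambda$ be independent elements, also independent of $\Lambda$, where $g_\lambda$ has the law of $g$ given $\Lambda=\lambda$. We may realize $g$ as $g_\Lambda$. By (2), the $g_\lambda$ are almost surely distinct. Theorem \ref{thm:inc}, applied conditionally on $\mathbf g$, gives $H(\Lambda)\le C\,\MI(\Lambda;gu\xi\mid\mathbf g,u)+C$. Finally,
\[
\MI(\Lambda;gu\xi\mid\mathbf g,u)\le\MI((\Lambda,\mathbf g);gu\xi\mid u)=\MI(g;gu\xi\mid u).\qedhere
\]
\end{proof}

Next we introduce dyadic-like partitions of $G$. Write $g=R_{\phi}\operatorname{diag}(\|g\|,\|g\|^{-1})R_{\phi'}$, where $R_\phi$ is the rotation by $2\pi\phi$ and $\phi,\phi'\in[0,1)$ are chosen measurably. For integers $t\ge0$ set
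\[
Z_t(g):=\big(\lfloor2^{t+2\lfloor\log\|g\|\rfloor}\phi\rfloor,\ \lfloor2^t\log\|g\|\rfloor,\ \lfloor2^t\phi'\rfloor\big).
\]
The level sets of $Z_t$ have $d_G$-diameter $O(2^{-t})$, and each splits into at most $8$ level sets of $Z_{t+1}$.

\begin{lem}\label{lem:nogain}
Let $g\sim\mu^{*n}$, $u\sim\mu^{*m}$ and $\xi\sim\nu$ be independent, where $m\asymp n$ and $t=O(n)$. As $n\to\infty$:
\begin{enumerate}
\item $H(Z_t(g))\le2\gamma\alpha n+3t+o(n)$;
\item if $t\ge(M+1)m$, then $\MI(g;gu\xi\mid Z_t(g),u)=o(n)$.
\end{enumerate}
\end{lem}

\begin{proof}
The last two coordinates of $Z_t(g)$ have entropy at most $2t+O(\log n)$. By (R1) and \eqref{eq:svd}, with probability tending to one, $\log\|g\|=\gamma n+o(n)$ and $d(x_g,g\xi)\le2^{-2\gamma n+o(n)}$. So the first coordinate has conditional entropy at most $t+o(n)$ given $\D_{\lfloor2\gamma n\rfloor}(g\xi)$ and the second coordinate. Now (1) follows from (R3).

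For (2), put $Z:=Z_t(g)$, $Y:=gu\xi$ and $l:=\lfloor2\gamma(n+m)\rfloor$. By the chain rule and (R3),
\begin{align*}
\MI(g;Y\mid Z,u)&=2\gamma\alpha(n+m)-\MI((Z,u);Y)\\
&\le2\gamma\alpha(n+m)-H(\nu,\D_l)+H(\D_l(Y)\mid Z,u).
\end{align*}
The first two terms sum to $o(n)$. Choose a point $g_0$ in each level set of $Z_t$. Then $gu=g_0uf$, where $f$ is within $O(\|u\|^22^{-t})=o(1)$ of the identity. Apply \eqref{eq:svd} to $g_0u$ and the point $f\xi$. By (R1), we get $d(Y,x_{g_0u})\le2^{-l+o(n)}$ with probability tending to one. Since $x_{g_0u}$ is a function of $(Z,u)$, the last term is $o(n)$ as well.
\end{proof}

\subsection{Proof of Theorem \ref{thm:furst}}

Call $E$ \emph{free} if, for every $n$ and two independent words $w,w'\sim p^{\otimes n}$, we have $\Pb(w\ne w',\,A_w(E)=A_{w'}(E))=0$. The polynomial map $E\mapsto A_w(E)$ determines $w$, since the ratio of the entries of its first column is the continued fraction $E-a_1-1/(E-a_2-\cdots)$. So for $w\ne w'$ the equality $A_w(E)=A_{w'}(E)$ has at most $n$ solutions. Hence the above probabilities sum over $E$ to at most $n$, and all but countably many $E$ are free.

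By (R3), $2\gamma\alpha\le h$ at every energy. Let $E$ be free with $\alpha<1$. It remains to show that $H(p,\mathcal A)\le2\gamma\alpha$ for every finite Borel partition $\mathcal A$ of $\R$.

Fix $\ep>0$, let $n$ be large, and put $g:=A_{V_1}\cdots A_{V_n}$. Define
\[
t_0:=\lceil\ep n\rceil,\qquad m_i:=\lfloor t_i/(M+1)\rfloor,\qquad t_{i+1}:=t_i+\lfloor\beta m_i/3\rfloor.
\]
Let $i_*$ be the first index with $\beta m_{i_*}\ge n\log|\mathcal A|$. The $t_i$ grow geometrically, so $i_*$ is bounded independently of $n$, and $m_i\asymp n$ for $i\le i_*$. Lemmas \ref{lem:reps} and \ref{lem:nogain}, with $m=m_i$, give
\[
H\big(Z_{t_{i+1}}(g)\mid Z_{t_i}(g)\big)=o(n)\qquad(i<i_*).
\]
Now let $\Lambda$ list the atoms of $\mathcal A$ containing $V_1,\dots,V_n$. Since $E$ is free, the same two lemmas, with $m=m_{i_*}$, give $H(\Lambda\mid Z_{t_{i_*}}(g))=o(n)$. Therefore
\[
nH(p,\mathcal A)=H(\Lambda)\le H(Z_{t_0}(g))+o(n)\le(2\gamma\alpha+3\ep)n+o(n).
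\]
Let $n\to\infty$ and then $\ep\to0$. \qed

\section{Decompositions of the density of states}\label{sec:dec}

\begin{defn}
Let $s\in(0,2)\setminus\{1\}$. A set $K\subset\operatorname{supp}N$ is \emph{$s$-uniform} if (R2), Lemma \ref{lem:smooth}, and Lemma \ref{lem:LD} with exponent $s/2$ hold with the same constants for all $E\in K$.
\end{defn}

The set $\{E\in\operatorname{supp}N:2\alpha(E)>s\}$ is covered by countably many $s$-uniform sets. Put $\varphi_k:=\Gamma_k$ if $s<1$, and $\varphi_k:=\Gamma_{k+1}-\Gamma_k$ if $s>1$. We write $K^{(r)}$ for the closed $r$-neighbourhood of $K$. This section is devoted to the following estimate.

\begin{prop}\label{prop:dec}
Let $K_0$ be $s$-uniform and let $\delta>0$. There exist $\ep,a,c\in(0,1/4)$ such that the following holds for every $K\subset K_0$ of sufficiently small diameter and all large $k$. Put $j:=\lfloor\ep k\rfloor$. If $f$ is a Borel function with $|f|\le1$ which vanishes outside $K^{(2^{-ak})}$, then
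\[
\Big|\int f(E)\,\Ex\varphi_k(\Theta(E))\,dE\Big|\le2^{-ck}+2^{\delta j+(k-sj)/2}\sup_{|J|=2^{j-k}}\|f\|_{L^2(J)},
\]
where the supremum is over intervals $J$.
\end{prop}

\subsection{Discarding rare events}

The next lemma lets us discard rare events which depend on the energy, even though there are exponentially many of them.

\begin{lem}\label{lem:decouple}
There is $c_0>0$ with the following property. Let $n\ge2$, $y:=2^{-c_0n}$ and $2^{-k}\le y$. Consider a family of disjoint intervals $J\subset I$ of length $y$. For each $J$ let $B_J$ be an event whose conditional probability given $V_{1-n},\dots,V_n$ is at most $\eta\le1$. Then
\[
\sum_J\int_J\Ex\big(1_{B_J}\Gamma_k(\Theta(E))\big)\,dE\le C(\eta+y).
\]
\end{lem}

\begin{proof}
Let $z_J$ be the centre of $J$ plus $iy$. By \eqref{eq:Prho}, $\int_J\Gamma_k(\Theta(E))\,dE\le Cy\,\cP(r_k\zeta(z_J))$. The gradient of $\cP$ is $O(y^{-2})$ on the disc of radius $1-cy$. So Lemma \ref{lem:weyl} gives, for small $c_0$,
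\[
\Ex\big|\cP(r_k\zeta(z_J))-\cP(r_k\zeta^{(n)}(z_J))\big|\le Cy^{-3}2^{-cn}\le Cy.
\]
Since $\zeta^{(n)}$ depends only on $V_{1-n},\dots,V_n$, it follows that
\[
\Ex\big(1_{B_J}\cP(r_k\zeta(z_J))\big)\le\eta\,\Ex\,\cP(r_k\zeta(z_J))+Cy.
\]
There are $O(1/y)$ intervals, and $\sum_Jy\,\Ex\,\cP(r_k\zeta(z_J))\le C$ by \eqref{eq:Prho} and \eqref{eq:comp}.
\end{proof}

\subsection{Regular words}

Let $w=(a_1,\dots,a_n)$ be a word over $\operatorname{supp}p$, and let $e_1,e_2$ be the standard basis of $\R^2$. For $0\le i\le n$ put $g_i:=A_{a_{i+1}}(E)\cdots A_{a_n}(E)$ and
\[
x_i:=g_i0\in\T,\qquad\sigma_i:=\log|g_ie_1|,\qquad b_i:=\frac{\langle g_ie_1,g_ie_2\rangle}{|g_ie_1|^2}.
\]
Also let $F_b(x):=\sin x/(\cos x+b\sin x)$. Since $\det g_i=1$, the vector $g_ie_2-b_ig_ie_1$ is $2^{-2\sigma_i}$ times the rotation of $g_ie_1$ by $\pi/2$. Consequently
\begin{equation}\label{eq:mob}
A_w(E)x=x_0+\arctan\big(2^{-2\sigma_0}F_{b_0}(x)\big),\qquad b_{i-1}-b_i=2^{-2\sigma_i}\chi(a_i,E,x_i),
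\end{equation}
where $\chi$ is a fixed smooth function. Differentiating the relation $x_{i-1}=A_{a_i}(E)x_i$ gives
\begin{equation}\label{eq:mono}
-\partial_Ex_i=\sum_{l>i}2^{2(\sigma_l-\sigma_i)}\cos^2x_l.
\end{equation}
We have $|\sin x_1|\le C|\cos x_2|$, so $-\partial_Ex_0\ge c$ on $I$ when $n\ge2$. Moreover $x_0=\pi/2$ for at most $n$ energies, so $x_0$ has total variation at most $\pi(n+1)$.

Given $\gamma_*>0$, say that $w$ is \emph{$\ell$-regular at $E$} if $|\sigma_i-\gamma_*(n-i)|\le\ell$ for all $i$.

\begin{lem}\label{lem:stable}
Let $\ell$ be large, with $2^\ell\ge n$, and let $w$ be $\ell$-regular at $E_0\in I$. Then on $\{E\in I:|E-E_0|\le2^{-8\ell}\}$ the word $w$ is $(\ell+1)$-regular, the derivatives of $x_0$, $\sigma_0$ and $b_0$ are at most $2^{11\ell}$ in modulus, and
\[
|b_0-b_i|\le2^{4\ell-2\gamma_*(n-i)}\qquad(0\le i\le n).
\]
\end{lem}

\begin{proof}
Consider the maximal interval around $E_0$ on which $w$ is $(\ell+1)$-regular. There \eqref{eq:mono} gives $|\partial_Ex_i|\le n2^{4\ell+4}$. Since $\sigma_i=\sum_{l>i}\log|A_{a_l}(E)\hat x_l|$, we get $|\partial_E\sigma_i|\le2^{7\ell}$. So the interval contains all $E\in I$ with $|E-E_0|\le2^{-8\ell}$. The bounds involving $b_i$ follow from \eqref{eq:mob} and $b_n=0$.
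\end{proof}

\subsection{Proof of Proposition \ref{prop:dec}}

Let $\gamma_*$ be the value of $\gamma$ at a point of $K$, and set
\[
n:=\Big\lfloor\frac{k-j}{2\gamma_*}\Big\rfloor,\quad n_1:=\lceil C_1j\rceil,\quad y_1:=2^{-c_0n_1},\quad L:=\lceil C_2k\rceil,\quad\ell:=\delta'j.
\]
The constants are chosen in the following order.
\begin{itemize}
\item $C_1$ is so large that $y_1\le2^{-10j}$ and $2n_1\min_I\gamma\ge10j$.
\item $C_2$ is so large that the right side of \eqref{eq:contr} is at most $2^{-4k}$ for $m=L$.
\item $\ep<1/20$ is so small that $n_1\le n/4$, that $y_1\ge2^{-ak}$ with $a:=1/5$, and that the last term in Lemma \ref{lem:smooth} is at most $2^{-10j}$ for $m=n-2n_1$ and $E\in K_0$.
\item $\delta'$ is small with respect to $\delta$ and $p$.
\item $\operatorname{diam}K$ is so small that $(n+L)|\gamma(E)-\gamma_*|\le\ell/2$ on $K$.
\end{itemize}
The constants in $O(\ell)$ below depend only on $p$. Powers of $k$ and constants depending on $K_0$ are absorbed into $2^\ell$. By (R1), at any energy in $K$ a random word of length at most $n+L$ is $\ell$-regular with probability at least $1-2^{-ck}$.

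Cover $K^{(y_1)}$ by disjoint intervals $J$ of length $y_1$ which meet it. For each $J$ choose $E_J\in K$ within $3y_1$ of all points of $J$. Let $w_\pm$ be the first $n$ letters of $V^\pm$, and $w'_\pm$ the next $L$ letters. Let $\xi'_\pm(E)$ be the limit point of $V^\pm$ with its first $n$ letters removed, so that $\xi_\pm(E)=A_{w_\pm}(E)\xi'_\pm(E)$. Call a family of events $(B_J)$ \emph{negligible} if
\[
\sum_J\int_J\Ex\big(1_{B_J}\Gamma_k(\Theta(E))\big)\,dE\le2^{-ck}.
\]

\subsubsection*{Step 1: the words $w_\pm$ are regular}

Let $R_J$ be the event that $w_+$ and $w_-$ are both $C_3\ell$-regular at $E_J$. We show that the complements of the $R_J$ are negligible for a suitable $C_3=C_3(p)$.

Choose $n_0=O(\ell)$ with $y_0:=2^{-c_0n_0}\le2^{-9\ell}$. Then $y_1\le y_0$, since $\delta'$ is small. Cover the union of the $J$ by disjoint intervals $J_0$ of length $y_0$, each with a point $E_{J_0}\in K$ at distance $O(y_0)$. Let $B_{J_0}$ be the event that $w_+$ or $w_-$, with its first $n_0$ letters removed, is not $\ell$-regular at $E_{J_0}$. This event is independent of $V_{1-n_0},\dots,V_{n_0}$ and has probability at most $2^{-ck}$.

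Suppose that $B_{J_0}$ does not occur and $J$ meets $J_0$. By Lemma \ref{lem:stable}, the shortened words are $(\ell+1)$-regular at $E_J$. Restoring $n_0$ letters costs $O(n_0)$, so $R_J$ holds. Lemma \ref{lem:decouple}, applied to the $J_0$, proves the claim.

\subsubsection*{Step 2: the tails}

For a given $J$, let $q_\pm:=2^{-2\sigma_0}$ and $b_\pm:=b_{n-n_1}$, computed for $w_\pm$ at the energy $E_J$. Note that $b_\pm$ depends only on the last $n_1$ letters of $w_\pm$. On $R_J$ we have
\begin{equation}\label{eq:range}
|\log q_\pm-(j-k)|\le O(\ell),\qquad|b_\pm|\le2^{O(\ell)}.
\end{equation}
Let $T_J^\pm$ be the event that $w'_\pm$ is $\ell$-regular at $E_J$, and that $x=\xi'_\pm(E_J)$ satisfies
\[
|\cos x+b_\pm\sin x|\ge2^{-\ell},\qquad\nu_{E_J}(\D_i(x))\le2^{-si/2}\ \text{ for all integers }i\ge\ell.
\]
By (R1), (R2) and Lemma \ref{lem:LD}, this event fails with conditional probability at most $2^{-ck}$ given $w:=(w_+,w_-)$. By Lemma \ref{lem:decouple}, with $n_1$ in place of $n$, the complements of the $T_J^\pm$ are negligible.

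Let $\lambda_\pm$ be the sub-probability measure on $\R$ given by
\[
\lambda_\pm(B):=\Pb\big(T_J^\pm\text{ and }F_{b_\pm}(\xi'_\pm(E_J))\in B\mid w\big).
\]
It depends on $w$ only through $b_\pm$, and it is supported in $[-2^\ell,2^\ell]$. We have $F_b'\ge(1+b^2)^{-1}$. So when $b_\pm$ satisfies \eqref{eq:range}, every interval of length $r$ has $\lambda_\pm$-measure at most $2^{O(\ell)}r^{s/2}$. By the standard Fej\'er kernel estimate,
\begin{equation}\label{eq:four}
\frac1T\int_{-T}^T|\widehat\lambda_\pm|^2\le2^{O(\ell)}T^{-s/2}\qquad(T>0).
\end{equation}

\subsubsection*{Step 3: most pieces have small $L^2$ norm}

Define a function on $\T$ by
\[
\psi_{J,w}(\vartheta):=\iint\varphi_k(\vartheta+q_+t+q_-t')\,d\lambda_+(t)\,d\lambda_-(t').
\]
Condition on the first $n_1$ and the last $n_1$ letters of $w_+$ and of $w_-$, and denote the conditional expectation by $\Ex'$. This fixes $b_\pm$ and $\lambda_\pm$. We may assume that $b_\pm$ satisfy \eqref{eq:range}, since otherwise $R_J$ fails. The variables $q_+$ and $q_-$ remain independent. Each $1/q_\pm$ has the form $Q(uv)$, where $u\sim\mu_{E_J}^{*(n-2n_1)}$ is the product over the middle letters, and $Q$ and $v$ are fixed.

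Let $\Delta$ be the interval of length $O(\ell)$ which contains $\log q_\pm$ according to \eqref{eq:range}. For $1\le|l|\le2^{k+j}$, the function $\tau\mapsto|\widehat\lambda_\pm(2l2^\tau)|^2$ is $2^{3j}$-Lipschitz on $\Delta$. Cut $\Delta$ into intervals of length about $2^{-10j}$ and apply Lemma \ref{lem:smooth} to each. With \eqref{eq:four} this gives
\begin{align*}
\Ex'\big(1_\Delta(\log q_\pm)\,|\widehat\lambda_\pm(2lq_\pm)|^2\big)&\le2^\ell\int_\Delta|\widehat\lambda_\pm(2l2^\tau)|^2\,d\tau+2^{-6j}\\
&\le2^{O(\ell)}(|l|2^{j-k})^{-s/2}.
\end{align*}

The Fourier coefficients of $\varphi_k$ are $r_k^{|l|}$ if $s<1$. If $s>1$ they are $O(|l|2^{-k}r_{k+1}^{|l|})$. In both cases the frequencies $l=0$ and $|l|>2^{k+j}$ contribute $O(1)$ to $\|\psi_{J,w}\|_2^2$. By Parseval's identity and the independence of $q_+$ and $q_-$,
\[
\Ex'\big(1_{R_J}\|\psi_{J,w}\|_2^2\big)\le2^{O(\ell)}\sum_{l\ne0}|\widehat\varphi_k(l)|^2(|l|2^{j-k})^{-s}+O(1)\le2^{k-sj+C_4\ell},
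\]
with $C_4=C_4(p)$. Let $W_J$ be the event that $R_J$ holds and
\begin{equation}\label{eq:L2}
\|\psi_{J,w}\|_2^2\le2^{k-sj+(C_4+1)\ell}.
\end{equation}
By Markov's inequality, $R_J\setminus W_J$ has conditional probability at most $2^{-\ell}$ given $V_{1-n_1},\dots,V_{n_1}$. Lemma \ref{lem:decouple} and Step 1 show that the complements of the $W_J$ are negligible.

\subsubsection*{Step 4: freezing the energy}

Put $\Theta_w(E):=A_{w_+}(E)0+A_{w_-}(E)0-\pi/2$, and for $E\in J$ put
\[
\widetilde\Theta(E):=\Theta_w(E)+q_+F_{b_+}(\xi'_+(E_J))+q_-F_{b_-}(\xi'_-(E_J)).
\]
Fix $E\in J$. By the choice of $L$, outside an event of probability $O(2^{-3k})$ we have $d(\xi'_\pm(E'),A_{w'_\pm}(E')0)\le2^{-k}$ for both $E'=E$ and $E'=E_J$.

Suppose that this holds together with $W_J\cap T_J^+\cap T_J^-$. Apply Lemma \ref{lem:stable} to $w'_\pm$ and to $w_\pm$. By the choice of $C_1$,
\[
d(\xi'_\pm(E),\xi'_\pm(E_J)),\quad|b_0-b_\pm|,\quad|2^{-2\sigma_0}/q_\pm-1|
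\]
are all at most $2^{-9j}$, where now $b_0$ and $\sigma_0$ are computed for $w_\pm$ at $E$. Near $(b_\pm,\xi'_\pm(E_J))$, the function $(b,x)\mapsto F_b(x)$ is bounded by $2^{O(\ell)}$ and is $2^{O(\ell)}$-Lipschitz. So \eqref{eq:mob} and \eqref{eq:range} give $d(\Theta(E),\widetilde\Theta(E))\le2^{-k-j}$, and hence
\[
|\varphi_k(\Theta(E))-\varphi_k(\widetilde\Theta(E))|\le C2^{-j}\Gamma_k(\Theta(E)).
\]
We also have $|\varphi_k|\le C\Gamma_k\le C2^k$ and $\int_I\rho_k\le C$. Combine these bounds with Steps 2 and 3, and average over the tails given $w$. The result is
\begin{equation}\label{eq:reduced}
\int f\,\Ex\varphi_k(\Theta)\,dE=\Ex\sum_J1_{W_J}\int_Jf(E)\,\psi_{J,w}(\Theta_w(E))\,dE+O(2^{-ck}).
\end{equation}

\subsubsection*{Step 5: integration over the energy}

Fix $w$. Choose $r=2^{j-k+O(\ell)}$, with $r\ge2^{j-k}$, such that on $R_J$ we have $|q_+t+q_-t'|\le r$ for all $t,t'\in[-2^\ell,2^\ell]$. By \eqref{eq:mono} and the remarks following it, $-\Theta_w'\ge c$ on $I$, and $\Theta_w$ has total variation $O(n)$.

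For $d(\vartheta,0)>2r$ we have $|\psi_{J,w}(\vartheta)|\le C\Gamma_k(\vartheta)$, and the integral of $\Gamma_k$ over this region is $O(2^{-j})$. So the energies with $d(\Theta_w(E),0)>2r$ contribute $O(n2^{-j})$ to the sum in \eqref{eq:reduced}.

The remaining energies form $O(n)$ intervals of length $O(r)$. On each of them $\Theta_w$ is injective, and each meets at most two of the $J$. By the Cauchy--Schwarz inequality and \eqref{eq:L2}, their total contribution is at most
\[
2^{O(\ell)}\,2^{(k-sj)/2}\sup_{|J'|=2^{j-k}}\|f\|_{L^2(J')}.
\]
By the choice of $\delta'$, the factor $2^{O(\ell)}$ is at most $2^{\delta j}$. This proves the proposition. \qed

\section{Proofs of the main results}\label{sec:main}

We begin by comparing $N$ with $\rho_k$. Let $a\in(0,1/4)$, let $Z\subset\operatorname{supp}N$ be compact, and let $B\subset Z^{(2^{1-k})}$ be a union of intervals of length at least $2^{-k}$. Put $f_B:=P_{2^{-k}}*1_B$. Then $f_B\ge c$ on $B$, and $f_B(E)\le C2^{(2a-1)k}/(1+E^2)$ outside $Z^{(2^{-ak})}$. By \eqref{eq:comp},
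\[
N(B)\le C\int_BP_{2^{-k}}*N\le C\int_BP_{2^{-k}}*\rho_k=C\int f_B\,\rho_k.
\]
Hence, for large $k$,
\begin{equation}\label{eq:NB}
N(B)\le C\int_{Z^{(2^{-ak})}}f_B\,\rho_k+C2^{-k/2}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}(1)}

By Theorem \ref{thm:furst}, $2\alpha(E)>1$ for all but countably many $E$ with $\gamma(E)<h$. Since $N$ has no atoms, it suffices to show that $N$ is absolutely continuous on the closure $\overline K$ of an $s$-uniform set $K$ with $s>1$. Subdividing $K$, we may assume that Proposition \ref{prop:dec} applies to it with $\delta=(s-1)/4$.

Put $U_k:=K^{(2^{-ak})}$, and take $f$ to be the sign of $\rho_{k+1}-\rho_k$ on $U_k$ and zero elsewhere. For all $k\ge k_0$ we obtain
\[
\int_{U_k}|\rho_{k+1}-\rho_k|\le2^{-ck}+2^{-(s-1)j/4}.
\]
So $\rho_*:=\rho_{k_0}+\sum_{k\ge k_0}1_{U_k}|\rho_{k+1}-\rho_k|$ is integrable on $I$. The sets $U_k$ decrease, so $\rho_k\le\rho_*$ on $U_k$. For compact $Z\subset\overline K$, apply \eqref{eq:NB} with $B=Z^{(2^{-k})}$ and let $k\to\infty$. This gives $N(Z)\le C\int_Z\rho_*$, as required. \qed

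\subsection{Proof of Theorem \ref{thm:main}(2)}

\subsubsection*{The lower bound}

Let $0<s'<s<1$ and let $K$ be $s$-uniform. By Theorem \ref{thm:furst}, it suffices to show that the lower local dimension of $N$ is at least $s'$ almost everywhere on $\overline K$. We may assume that Proposition \ref{prop:dec} applies to $K$ with $\delta=(s-s')/4$.

Let $B_k$ be the union of the $D'\in\D_k$ which meet $\overline K$ and satisfy $N(D')\ge2^{-s'j}N(D)>0$, where $D'\subset D\in\D_{k-j}$. Every interval $J$ of length $2^{j-k}$ meets $B_k$ in measure at most $2^{s'j-k+1}$. Averaging over translates of $J$, we get
\[
\|f_{B_k}\|_{L^2(J)}^2\le\int_Jf_{B_k}\le2^{s'j-k+1}.
\]
By \eqref{eq:NB} and Proposition \ref{prop:dec}, $N(B_k)\le C2^{-ck}+C2^{-(s-s')j/4}$. This is summable in $k$. So for $N$-almost every $E\in\overline K$ and all large $k$,
\[
N(\D_k(E))\le2^{-s'j}N(\D_{k-j}(E)).
\]
By induction on $k$, $N(\D_k(E))=O_E(2^{-s'k})$. Lower local dimensions computed with dyadic intervals and with balls agree almost everywhere, so the claim follows.

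\subsubsection*{The upper bound}

The upper local dimension of any measure on $\R$ is at most $1$ almost everywhere, so we may assume $h<\infty$. We use the localization theorem \cite{CKM,BDF}: almost surely $\cH$ has pure point spectrum, and every eigenfunction $\psi$ with eigenvalue $E$ satisfies
\[
\limsup_{|n|\to\infty}\frac1{|n|}\log|\psi(n)|\le-\gamma(E).
\]
Also, almost surely $\prod_{-n<i\le n}p\{V_i\}=2^{-2hn+o(n)}$. Since $N$ is the average of the spectral measures, it suffices to bound the upper local dimension at an eigenvalue $E$ of a realization with these properties.

Let $0<\ep<\gamma(E)$ and let $n$ be large. Let $w_\pm$ be the first $n$ letters of $V^\pm$ for this realization. Let $z_+$ and $z_-$ be the directions of $(\psi(n),\psi(n+1))$ and $(\psi(1-n),\psi(-n))$. Then
\[
A_{w_+}z_++A_{w_-}z_-=\pi/2,\qquad|A_{w_\pm}\hat z_\pm|\ge2^{(\gamma-\ep)n}.
\]
Extend $w_\pm$ by independent random words $w'_\pm$ of length $2n$, and put $z'_\pm:=A_{w'_\pm}0$. By (R1), (R2) and \eqref{eq:svd}, with probability at least $1/2$ we have, for both signs,
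\[
|A_{w'_\pm}e_1|\ge2^{\gamma n},\qquad|A_{w_\pm}\hat z'_\pm|\ge c\|A_{w_\pm}\|.
\]
Put $r:=2^{-2(\gamma-\ep)n}$. On this event $|A_{w_\pm}A_{w'_\pm}e_1|\ge c/r$, and \eqref{eq:dist} gives $d(A_{w_\pm}z'_\pm,A_{w_\pm}z_\pm)\le Cr$.

For the extended potential, take the solution at energy $E$ which vanishes at $3n+1$ and the solution which vanishes at $-3n$. Normalize each so that its values at the sites $0,1$ form a unit vector. With a suitable choice of sign, these two vectors differ by $O(r)$. Use the first solution on $[1,3n]$, the second on $[1-3n,0]$, and zero elsewhere. The resulting vector $\phi$ satisfies $\|(\cH-E)\phi\|\le Cr\|\phi\|$.

Thus a box of length $6n$ carries such an approximate eigenfunction with probability at least $2^{-2hn-o(n)}$. For boxes separated by two sites, both the vectors $\phi$ and their images under $\cH-E$ have disjoint supports. Counting eigenvalues by the min--max principle and the law of large numbers, we obtain
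\[
N([E-Cr,E+Cr])\ge2^{-2hn-o(n)}/(6n+2).
\]
So the upper local dimension at $E$ is at most $h/(\gamma(E)-\ep)$. Let $\ep\to0$. \qed

\subsection{Proof of Corollary \ref{cor:weak}}

We may assume that $h<\infty$ and, after shifting the energy, that the potential has mean zero. Let $\sigma^2$ be its variance. The map $S\mapsto\Ex(A_{V_1}SA_{V_1}^{\top})$ on symmetric matrices preserves the positive semidefinite cone, so its spectral radius is an eigenvalue. By Jensen's inequality this radius is at least $2^{2\gamma(E)}$. A direct computation shows that an eigenvalue $x>1$ satisfies
\[
E^2=\frac{(x+1)^2}x-\sigma^2\,\frac{x+1}{x-1}.
\]
The right side is increasing for $x>1$. Hence $\gamma(E)<h$ whenever $E^2$ is smaller than its value at $x=4^h$.

For the potential $(\lambda V_n)$, this value tends to $(4^h+1)^2/4^h>4$ as $\lambda\to0$, while the spectrum shrinks to $[-2,2]$. So $\gamma<h$ on the whole spectrum for small $\lambda$. In the Anderson--Bernoulli model $h=1$ and $\sigma=\lambda$, and the condition reads $12E^2+20\lambda^2<75$. It holds for all $|E|\le2+\lambda$ when $\lambda\le0.43$. Theorem \ref{thm:main}(1) completes the proof. \qed

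\begin{thebibliography}{99}

\bibitem{ARW} A. Algom, F. Rodriguez Hertz and Z. Wang. Absolutely continuous convolutions and projections of fractal measures. arXiv:2609.36035.

\bibitem{BHR} B. B\'ar\'any, M. Hochman and A. Rapaport. Hausdorff dimension of planar self-affine sets and measures. \emph{Invent. Math.} 216 (2019), 601--659.

\bibitem{BQ} Y. Benoist and J.-F. Quint. \emph{Random walks on reductive groups}. Springer, 2016.

\bibitem{BD} J. Bezerra and P. Duarte. Upper bound on the regularity of the Lyapunov exponent for random products of matrices. \emph{Comm. Math. Phys.} 403 (2023), 829--875.

\bibitem{Bo1} J. Bourgain. On the Furstenberg measure and density of states for the Anderson--Bernoulli model at small disorder. \emph{J. Anal. Math.} 117 (2012), 273--295.

\bibitem{Bo2} J. Bourgain. An application of group expansion to the Anderson--Bernoulli model. \emph{Geom. Funct. Anal.} 24 (2014), 49--62.

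\bibitem{BDF} V. Bucaj, D. Damanik, J. Fillman, V. Gerbuz, T. VandenBoom, F. Wang and Z. Zhang. Localization for the one-dimensional Anderson model via positivity and large deviations for the Lyapunov exponent. \emph{Trans. Amer. Math. Soc.} 372 (2019), 3619--3667.

\bibitem{CK} M. Campanino and A. Klein. A supersymmetric transfer matrix and differentiability of the density of states in the one-dimensional Anderson model. \emph{Comm. Math. Phys.} 104 (1986), 227--241.

\bibitem{CKM} R. Carmona, A. Klein and F. Martinelli. Anderson localization for Bernoulli and other singular potentials. \emph{Comm. Math. Phys.} 108 (1987), 41--66.

\bibitem{CL} R. Carmona and J. Lacroix. \emph{Spectral theory of random Schr\"odinger operators}. Birkh\"auser, 1990.

\bibitem{Fa} K. J. Falconer. Hausdorff dimension and the exceptional set of projections. \emph{Mathematika} 29 (1982), 109--115.

\bibitem{FK} H. Furstenberg and Y. Kifer. Random matrix products and measures on projective spaces. \emph{Israel J. Math.} 46 (1983), 12--32.

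\bibitem{GK} A. Gorodetski and V. Kleptsyn. Log-H\"older continuity of the rotation number. Preprint, 2024.

\bibitem{HV} E. Hart and B. Vir\'ag. H\"older continuity of the integrated density of states in the one-dimensional Anderson model. \emph{Comm. Math. Phys.} 355 (2017), 839--863.

\bibitem{Ho} M. Hochman. On self-similar sets with overlaps and inverse theorems for entropy. \emph{Ann. of Math.} 180 (2014), 773--822.

\bibitem{HSh} M. Hochman and P. Shmerkin. Local entropy averages and projections of fractal measures. \emph{Ann. of Math.} 175 (2012), 1001--1059.

\bibitem{HS} M. Hochman and B. Solomyak. On the dimension of Furstenberg measure for $SL_2(\R)$ random matrix products. \emph{Invent. Math.} 210 (2017), 815--875.

\bibitem{KK} S. Kittle and C. Kogler. The exact overlaps conjecture for self-similar measures on the real line. arXiv:2610.10511.

\bibitem{LL} F. Ledrappier and P. Lessa. Exact dimension of Furstenberg measures. \emph{Geom. Funct. Anal.} 33 (2023), 245--298.

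\bibitem{LP} \'E. Le Page. R\'epartition d'\'etat d'un op\'erateur de Schr\"odinger al\'eatoire. In \emph{Probability measures on groups VII}, Lecture Notes in Math. 1064, Springer, 1984, 309--367.

\bibitem{Li} J. Li. Fourier decay, renewal theorem and spectral gaps for random walks on split semisimple Lie groups. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 55 (2022), 1613--1653.

\bibitem{MM} F. Martinelli and L. Micheli. On the large-coupling-constant behavior of the Liapunov exponent in a binary alloy. \emph{J. Stat. Phys.} 48 (1987), 1--18.

\bibitem{OAI} OpenAI. The entropy-rate dimension formula for self-similar measures on the line. Preprint, 2026.

\bibitem{Ra} A. Rapaport. On self-affine measures associated to strongly irreducible and proximal systems. arXiv preprint, 2022.

\bibitem{SS} P. Shmerkin and B. Solomyak. Absolute continuity of self-similar measures, their projections and convolutions. \emph{Trans. Amer. Math. Soc.} 368 (2016), 5125--5151.

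\bibitem{ST} B. Simon and M. Taylor. Harmonic analysis on $SL(2,\R)$ and smoothness of the density of states in the one-dimensional Anderson model. \emph{Comm. Math. Phys.} 101 (1985), 1--19.

\bibitem{We} F. Wegner. Bounds on the density of states in disordered systems. \emph{Z. Phys. B} 44 (1981), 9--15.

\end{thebibliography}

\end{document}
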